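\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{que}[equation]{Question}

\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{dfn}[equation]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Witt kernels of quadrics need not be Pfister ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quadratic forms, Witt kernels, Pfister forms, equivariant Chow groups.}

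\begin{document}

\begin{abstract}
For every $n\geq 28$ we construct a quadratic form $q$ of dimension $n$ over a field $F$ such that the kernel of $W(F)\to W(F(q))$ is not generated by Pfister forms. This gives a negative answer to a question going back to the work of Elman, Lam, Wadsworth and Fitzgerald. The example comes from an intersection of fourteen Witt kernels of quadratic extensions, and the obstruction is an equivariant cycle of codimension four.
\end{abstract}

\maketitle

\section{Introduction}

Function fields of quadrics are among the basic tools of the algebraic theory of quadratic forms. They appear in the proof of the Hauptsatz of Arason and Pfister \cite{AP}, in Knebusch's theory of generic splitting \cite{Kn} and in the proof of the Milnor conjecture on the Witt ring \cite{OVV}. In each case one needs to know what is killed by the extension $F(q)/F$. For a quadratic form $q$ over a field $F$ of characteristic not $2$ the ideal
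$$W(F(q)/F)=\ker\bigl(W(F)\to W(F(q))\bigr)$$
is called the {\it Witt kernel} of $q$. To determine it is Problem D of Lam \cite{La77}.

If $q$ is a neighbor of a Pfister form $\pi$, then the Witt kernel is generated by $\pi$. In \cite{ELW} Elman, Lam and Wadsworth studied {\it Pfister ideals}, that is, ideals of $W(F)$ generated by Pfister forms, with Witt kernels as a principal source of examples. In \cite{Fi} Fitzgerald computed $W(F(q)/F)$ for forms of small dimension and for fields of small Hasse number. The kernels he obtained are again Pfister ideals. For the analogous kernels in Galois cohomology of low degree we refer to Kahn, Rost and Sujatha \cite{KRS}. These results suggest the following general answer to Lam's problem, which to our knowledge has remained undecided.

\begin{que}[{cf.\ \cite{ELW}, \cite{Fi}}]
\label{question}
Is $W(F(q)/F)$ a Pfister ideal for every field $F$ and every quadratic form $q$ over $F$?
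\end{que}

An anisotropic Pfister form lies in $W(F(q)/F)$ if and only if it has a subform similar to $q$. Thus a positive answer would describe the Witt kernel completely.

We show that the answer to Question \ref{question} is negative in every dimension $\dim q\geq 28$, over fields finitely generated over $\C$ (Theorem \ref{quadric}). We deduce this from our main result (Theorem \ref{main}), which provides a field $k$ and elements $a_1,\dots,a_{14}\in k^\times$ such that
\begin{equation}
\label{intersection}
\bigcap_{i=1}^{14} W\bigl(k(\sqrt{a_i})/k\bigr)
\end{equation}
is not a Pfister ideal. The form which cannot be expressed through Pfister forms of the kernel is explicit. It is the Scharlau transfer of a Pfister form along a cyclic extension of degree $63$. Consequently, the property of being a sum of scalar multiples of Pfister forms containing $q$ does not descend along extensions of odd degree (Corollary \ref{descent}).

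The example is constructed in Section 3. We take $63$ generic $3$-fold Pfister forms, all containing the binary forms $\qf{1,-a_i}$, and permute them cyclically. If their sum were a combination of invariant Pfister forms from (\ref{intersection}), then one of the latter would stay anisotropic under a large family of specializations. In Section 4 we attach to this Pfister form an equivariant cycle of codimension $4$. Its value at a suitable fixed point is a quartic form in six variables over $\F_2$ with no non-trivial zero, which contradicts the theorem of Chevalley. Section 5 passes from the ideal (\ref{intersection}) to the Witt kernel of a single quadric.

Apart from classical facts on quadratic forms, we use equivariant resolution of singularities and localization at fixed points. The idea of studying a field of invariants through the fixed points of abelian subgroups on a resolved model is due to Reichstein and Youssin \cite{RY}.

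\section{Preliminaries and notation}

\subsection{Quadratic forms}
From now on all fields of definition of forms and varieties contain $\C$. In particular, $-1$ is a square, and we write $\pf{c_1,\dots,c_n}=\qf{1,c_1}\otimes\dots\otimes\qf{1,c_n}$. We use the following facts, which can be found in \cite{La05}.
\begin{itemize}
\item An isotropic Pfister form is hyperbolic.
\item An anisotropic form over $K$ which becomes hyperbolic over $K(\sqrt c)$ is divisible by $\qf{1,c}$.
\item If $q$ represents $1$ and an anisotropic Pfister form $\rho$ becomes hyperbolic over $K(q)$, then $q$ is a subform of $\rho$ (the subform theorem).
\item The map $W(K)\to W(L)$ is injective if $[L:K]$ is odd.
\item An element of $W(K(s))$ whose second residues vanish at all closed points of $\Aff^1_K$ comes from $W(K)$ (Milnor's exact sequence).
\end{itemize}
We also use Springer's theorem on forms over iterated Laurent series fields. It gives a ring isomorphism
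\begin{equation}
\label{springer}
W\bigl(K((t_1))\dots((t_m))\bigr)\simeq W(K)[\Lambda],
\end{equation}
where $\Lambda\simeq(\Z/2)^m$ is the group of monomials in the $t_i$ modulo squares. More precisely, every anisotropic form is isometric to $\perp_{t\in\Lambda}t\,\varphi_t$ for uniquely determined anisotropic forms $\varphi_t$ over $K$, called its {\it residue forms}, and every such sum is anisotropic.

\subsection{A field with eight square classes}
We put
$$E=\C((x_1))((x_2))((x_3)),\qquad E'=E(\sqrt{x_1},\sqrt{x_2},\sqrt{x_3}),$$
and denote by $B=\{\pm1\}^3$ the Galois group of $E'/E$. A character $\psi$ of $B$ is given by a triple of exponents in $\{0,1\}$. For any triple $c=(c_1,c_2,c_3)$ we write $c^\psi$ for the monomial with these exponents. Let $\Psi$ be the set of the seven non-trivial characters. The elements $x^\psi$, $\psi\in\Psi$, represent the non-trivial square classes of $E$.

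By (\ref{springer}) the anisotropic forms over $E$ correspond to the subsets of $E^\times/E^{\times2}$. A form $\pf{c_1,c_2,c_3}$ is anisotropic if and only if the classes of $c_1,c_2,c_3$ are independent. In this case it is isometric to $\omega=\pf{x_1,x_2,x_3}$.

We equip $E$ with the $x_3$-adic topology. The square classes are open. If $T$ is a smooth irreducible $E$-variety and $T^0\subset T$ is a non-empty Zariski open subset, then $T^0(E)$ is dense in $T(E)$ by the implicit function theorem.

For a field extension $K/E$ we set
$$\mathcal N(K)=\bigcap_{\psi\in\Psi}W\bigl(K(\sqrt{x^\psi})/K\bigr).$$

\begin{lemma}
\label{eight}
If $K/E$ is finite, then a non-zero anisotropic form in $\mathcal N(K)$ has dimension $8$.
\end{lemma}
\begin{proof}
If some $x^\psi$, $\psi\in\Psi$, is a square in $K$, then $\mathcal N(K)=0$. Assume that this is not the case. The field $K$ is again a field of iterated Laurent series over $\C$ in three variables. Hence the $x^\psi$ represent all its non-trivial square classes, and its anisotropic forms correspond to the subsets of $K^\times/K^{\times2}$. An anisotropic form in $\mathcal N(K)$ is divisible by every $\qf{1,x^\psi}$. The corresponding subset is therefore stable under all translations, so it is empty or the whole group.
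\end{proof}

\begin{lemma}
\label{rigid}
Let $T$ be a smooth irreducible variety which is rational over $E$. Let $f_1,f_2,f_3$ be invertible regular functions on $T$ such that $\rho=\pf{f_1,f_2,f_3}$ belongs to $\mathcal N(E(T))$. Then the class of $\rho(t)=\pf{f_1(t),f_2(t),f_3(t)}$ in $W(E)$ does not depend on $t\in T(E)$.
\end{lemma}
\begin{proof}
For each $\psi\in\Psi$ choose an isotropic vector of $\rho$ over $E(T)(\sqrt{x^\psi})$. Let $T^0\subset T$ be a non-empty open subset, isomorphic to an open subset of an affine space, on which these seven vectors are regular and nowhere zero. The function $t\mapsto\rho(t)$ is locally constant and $T^0(E)$ is dense. So it suffices to compare two points of $T^0(E)$.

Restricting $\rho$ to the line through these points, we obtain a $3$-fold Pfister form $\rho_1\in\mathcal N(E(s))$. Let $P$ be a closed point of the line. Either none or exactly four of the eight diagonal entries of $\rho_1$ have odd order at $P$. Hence the second residue of $\rho_1$ at $P$ has dimension at most $4$. It lies in $\mathcal N(E(P))$, because residues commute with extensions of constants. By Lemma \ref{eight} it is zero. Thus $\rho_1$ comes from an element of $W(E)$, and this element is the value of $\rho$ at both points.
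\end{proof}

\subsection{Equivariant Chow groups}
Let $H$ be an elementary abelian $2$-group acting on a smooth quasi-projective complex variety $X$. We denote by $\Ch_H(X)$ the equivariant Chow ring modulo $2$ (see \cite{EG}, \cite{To}). It has pull-backs, proper push-forwards and localization sequences, all compatible with restriction to subgroups.

The ring $S(H)=\Ch_H(\operatorname{Spec}\C)$ is the symmetric algebra over $\F_2$ of the character group of $H$, where a character is identified with its first Chern class. If $H$ acts trivially on $Y$, then
\begin{equation}
\label{kunneth}
\Ch_H(Y)=\Ch(Y)\otimes S(H).
\end{equation}
Both facts follow from the projective bundle theorem and the localization sequence, since the classifying space of $\mu_2$ is approximated by the complement of the zero section in $\mathcal O(2)$ over a projective space.

For $w\in\Ch_H(X)$ and a closed point $z$ of the fixed locus $X^H$ we write $w(z)\in S(H)$ for the restriction of $w$ to $z$. By (\ref{kunneth}) it depends only on the connected component of $X^H$ containing $z$.

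For a smooth variety $Y$ let $\mathcal T(Y)\subset\Ch(Y)$ be the image of the torsion subgroup of $\CH(Y)$. This is an ideal, it is preserved by pull-backs and proper push-forwards, and it vanishes for a point. The next lemma is a form of the localization theorem.

\begin{lemma}
\label{localization}
Let $p\colon\widetilde X\to X$ be a projective $H$-equivariant morphism of smooth quasi-projective varieties. Assume that the restriction of $\delta\in\Ch_H(\widetilde X)$ to $\widetilde X^H$ lies in $\mathcal T(\widetilde X^H)\otimes S(H)$. Then $(p_*\delta)(z)=0$ for every $z\in X^H$.
\end{lemma}
\begin{proof}
Let $y$ be a closed point of $\widetilde X\setminus\widetilde X^H$. There is a non-trivial character $\chi$ of $H$ which is trivial on the stabilizer of $y$. On a small invariant open neighborhood of $y$ there is an invertible function of weight $\chi$, so the equivariant line bundle $\chi$ is trivial there. Cover $\widetilde X\setminus\widetilde X^H$ by finitely many such open sets $U_1,\dots,U_m$, with characters $\chi_1,\dots,\chi_m$.

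By the localization sequence, multiplication by $\chi_\nu$ takes a class supported on a closed invariant subset $C$ to a class supported on $C\setminus U_\nu$. Hence the non-zero element $e=c_1(\chi_1)\cdots c_1(\chi_m)$ of $S(H)$ is equal in $\Ch_H(\widetilde X)$ to $i_*\gamma$, where $i\colon\widetilde X^H\to\widetilde X$ is the inclusion and $\gamma\in\Ch_H(\widetilde X^H)$. The projection formula gives
$$e\cdot p_*\delta=p_*i_*(\gamma\cdot i^*\delta).$$
The right hand side is the push-forward to $X$ of a class $\gamma'\in\mathcal T(X^H)\otimes S(H)$. Its restriction to $z$ is a multiple of $\gamma'(z)=0$ by the self-intersection formula. Since $S(H)$ is a domain, the lemma follows.
\end{proof}

Finally, we recall the Dickson invariant of degree $4$. Let $d(y_1,y_2,y_3)$ be the coefficient of $T^4$ in
$$\prod_{v\in\F_2^3}(T+v_1y_1+v_2y_2+v_3y_3).$$
It is invariant under $\mathrm{GL}_3(\F_2)$. Substituting for $y_1,y_2,y_3$ any basis of the character group of $B$, we therefore obtain the same element $d_B\in S(B)$. Let $C\subset B$ be a subgroup of order $2$, and write $S(C)=\F_2[y]$. The above product restricts to $T^4(T+y)^4$ on $C$. Hence
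\begin{equation}
\label{dickson}
d_B|_C=y^4\neq0.
\end{equation}

\section{A generic family of Pfister forms}

We fix the index sets
$$I=\{1,2\}\times\Psi,\qquad J=A\setminus\{1\},\quad\text{where } A=B\times B.$$
Thus $|I|=14$ and $|J|=63$. The group structure of $A$ will be used only in Section 4.

Let $Z$ be the complex variety with coordinates
$$a_i\in\Gm,\qquad b_j=(b_{j1},b_{j2},b_{j3})\in\Gm^3,\qquad u_{ij}=(u_{ij\psi})_{\psi\in\Psi}\in\Aff^7$$
for $i\in I$ and $j\in J$, given by the equations
\begin{equation}
\label{Z}
\sum_{\psi\in\Psi}b_j^\psi\,u_{ij\psi}^2=a_i .
\end{equation}
It is a fiber product of smooth affine quadric bundles over a torus, so it is smooth and irreducible. Let $M=\C(Z)$, and consider the Pfister forms
$$\pi_j=\pf{b_{j1},b_{j2},b_{j3}}=\qf1\perp\pi_j'$$
over $M$. Equation (\ref{Z}) reads $\pi_j'(u_{ij})=a_i$. Hence
\begin{equation}
\label{subform}
\qf{1,a_i}\text{ is a subform of }\pi_j\text{ for all }i\in I,\ j\in J.
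\end{equation}

Choose a cyclic permutation of $J$ of order $63$. It defines an automorphism of $Z$ which fixes the functions $a_i$. Let $k\subset M$ be its fixed field, and put
$$\mathcal J=\bigcap_{i\in I}W\bigl(k(\sqrt{a_i})/k\bigr),\qquad \varphi=\Tr_{M/k}(\pi_{j_0}),$$
where $j_0$ is any element of $J$. Since $M/k$ is Galois, we have
\begin{equation}
\label{sum}
\varphi_M\simeq\ \perp_{j\in J}\pi_j .
\end{equation}
By (\ref{subform}) this form is hyperbolic over every $M(\sqrt{a_i})$. As $[M:k]$ is odd, we get $\varphi\in\mathcal J$.

\begin{dfn}
\label{special}
Let $j\in J$ and $\kappa\in\{1,2\}$. A point $\zeta\in Z(E)$ is {\it special of type $(j,\kappa)$} if
\begin{enumerate}
\item $b_{jl}(\zeta)\in x_lE^{\times2}$ for $l=1,2,3$,
\item $a_{(\kappa,\psi)}(\zeta)\in x^\psi E^{\times2}$ for all $\psi\in\Psi$,
\item the form $\pi'_h(\zeta)$ is isotropic for all $h\in J\setminus\{j\}$.
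\end{enumerate}
\end{dfn}

These conditions depend only on square classes, so they define an open subset of $Z(E)$. For every $j$ there is a point having both types $(j,1)$ and $(j,2)$. Indeed, equations (\ref{Z}) are solvable for $b_j=x$, $a_{(1,\psi)}=a_{(2,\psi)}=x^\psi$ and $b_h=(1,1,1)$, $h\neq j$. By density, every non-empty Zariski open subset of $Z$ contains such a point.

\begin{prop}
\label{constant}
Let $f_1,f_2,f_3\in k^\times$ be such that $\rho=\pf{f_1,f_2,f_3}\in\mathcal J$. Let $Z^0\subset Z$ be the open subset on which the $f_l$ are regular and invertible. Then $\rho(\zeta)\in W(E)$ is the same for all special points $\zeta\in Z^0(E)$.
\end{prop}
\begin{proof}
Fix a type $(j,\kappa)$. Let $T$ be the $E$-variety whose points consist of a point of $Z$, of elements $\beta_l$ and $s_\psi$ with
$$b_{jl}=x_l\beta_l^2\quad(l=1,2,3),\qquad a_{(\kappa,\psi)}=x^\psi s_\psi^2\quad(\psi\in\Psi),$$
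and of a point $v_h$ of the projective quadric $\pi_h'=0$ for each $h\neq j$. It is a fiber product of smooth quadric bundles over a torus, hence smooth and irreducible. The morphism $T\to Z_E$ is dominant, and the image of $T(E)$ is the set of special points of type $(j,\kappa)$.

We claim that $T$ is rational over $E$. To see this, we introduce the coordinates in the following order.
\begin{itemize}
\item The coordinates $\beta_l$ and $s_\psi$ are free.
\item For $i=(\kappa,\psi)$ the vector $u_{ij}$ runs over a smooth quadric with a rational point. The only non-zero coordinate of this point is $u_{ij\psi}=s_\psi/\beta^\psi$.
\item For the other seven indices $i$ the vector $u_{ij}$ is free and determines $a_i$.
\item For $h\neq j$ the equation $\pi_h'(v_h)=0$ has degree one in $b_{h3}$. So $b_{h1}$, $b_{h2}$ and $v_h$ are free and determine $b_{h3}$.
\item The forms $\pi'_h$, $h\neq j$, are now isotropic. Hence the quadrics $\pi_h'(u_{ih})=a_i$ are rational.
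\end{itemize}
This proves the claim.

In the field $E(T)\supset k$ the elements $a_{(\kappa,\psi)}$ and $x^\psi$ have the same square class. Therefore $\rho_{E(T)}\in\mathcal N(E(T))$. By Lemma \ref{rigid}, applied to the preimage of $Z^0$ in $T$, the form $\rho$ takes a single value on the special points of type $(j,\kappa)$ in $Z^0(E)$.

This value does not depend on $\kappa$, since $Z^0(E)$ contains a point of both types $(j,1)$ and $(j,2)$. It does not depend on $j$, since the functions $f_l$ are invariant under a group which permutes $J$ transitively.
\end{proof}

\begin{cor}
\label{onerho}
Assume that $\varphi$ lies in the ideal generated by the Pfister forms contained in $\mathcal J$. Then there exist $f_1,f_2,f_3\in k^\times$ and a non-empty open subset $Z^0\subset Z$ such that $f_1(\zeta),f_2(\zeta),f_3(\zeta)$ are independent in $E^\times/E^{\times2}$ for every special point $\zeta\in Z^0(E)$.
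\end{cor}
\begin{proof}
Write $\varphi=\sum_\nu\qf{c_\nu}\rho_\nu$ with Pfister forms $\rho_\nu\in\mathcal J$ and $c_\nu\in k^\times$. By (\ref{sum}) we have $\sum_j\pi_j=\sum_\nu\qf{c_\nu}\rho_\nu$ in $W(M)$. This equality, as well as the isotropy of each $\rho_\nu$ over each $M(\sqrt{a_i})$, spreads out to a non-empty open subset of $Z$. At a special point $\zeta$ of this subset we get
$$\omega=\sum_\nu\qf{c_\nu(\zeta)}\rho_\nu(\zeta),\qquad \rho_\nu(\zeta)\in\mathcal N(E).$$
Hence some $\rho_\nu(\zeta)$ is anisotropic. By Lemma \ref{eight} this $\rho_\nu$ is a $3$-fold Pfister form. It remains to apply Proposition \ref{constant} to it.
\end{proof}

\section{Main result}

We keep the field $k$, the ideal $\mathcal J$ and the form $\varphi$ of the previous section.

\begin{thm}
\label{main}
The form $\varphi\in\mathcal J$ does not belong to the ideal of $W(k)$ generated by the Pfister forms contained in $\mathcal J$. In particular, $\mathcal J$ is not a Pfister ideal.
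\end{thm}

We have to show that functions as in Corollary \ref{onerho} do not exist. We first explain, for an arbitrary action, how such functions produce an equivariant cycle.

Let $\Pi$ be an elementary abelian $2$-group acting faithfully on a smooth irreducible quasi-projective complex variety $X$. Let $\theta\colon B\to\Pi$ be an embedding. A {\it $\theta$-point} of $X$ is a point $\xi\in X(E')$ on which the Galois action of every $\sigma\in B$ agrees with the action of $\theta(\sigma)$. If a function $g$ is regular at $\xi$ and is semi-invariant of weight $\psi$ under $B$, then
\begin{equation}
\label{weight}
g(\xi)\in\sqrt{x^\psi}\,E .
\end{equation}
In particular, invariant functions take values in $E$.

Let $f_1,f_2,f_3$ be non-zero $\Pi$-invariant rational functions on $X$. We call $\theta$ {\it good} if $f_1(\xi),f_2(\xi),f_3(\xi)$ are independent in $E^\times/E^{\times2}$ for all $\theta$-points $\xi$ of some non-empty open subset of $X$.

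\begin{prop}
\label{cycle}
There exists a class $w\in\Ch^4_\Pi(X)$ such that for every good embedding $\theta\colon B\to\Pi$ and every point $z\in X^{\theta(B)}$ we have $w(z)=d_B$ in $S(B)$.
\end{prop}
\begin{proof}
We choose a projective birational $\Pi$-equivariant morphism $p\colon\widetilde X\to X$ with $\widetilde X$ smooth, such that the divisors of $f_1,f_2,f_3$ are supported on an invariant divisor $D$ with simple normal crossings. We also require that two distinct components of $D$ in the same $\Pi$-orbit do not meet. Such a model is obtained by equivariant resolution of singularities, followed by blowing up the intersections of components in the order of increasing dimension (see \cite[\S3]{RY}).

Write $\Div(f_l)=2D_l+D_l'$, where all multiplicities of $D_l'$ are $0$ or $1$. The divisors $D_l$ are invariant, so the sheaves $L_l=\mathcal O(D_l)\subset\C(X)$ are $\Pi$-equivariant line bundles. We put
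$$\widetilde w=d\bigl(c_1(L_1),c_1(L_2),c_1(L_3)\bigr)\in\Ch^4_\Pi(\widetilde X),\qquad w=p_*\widetilde w .$$

Let $\theta$ be good, and let $B$ act through $\theta$. Let $\tilde z$ be any closed point of $\widetilde X^B$. The components of $D$ through $\tilde z$ are $B$-stable. Hence there is a regular system of parameters $t_1,\dots,t_N$ at $\tilde z$, semi-invariant of weights $\mu_1,\dots,\mu_N$, such that
$$f_l=e_l\prod_{\nu=1}^N t_\nu^{m_{l\nu}}$$
with integers $m_{l\nu}$ and units $e_l$. The units are semi-invariant and do not vanish at $\tilde z$, so they are invariant.

Choose $c_1,\dots,c_N\in E^\times$. For all sufficiently small $r_1,\dots,r_N\in E^\times$ the substitution
$$t_\nu\mapsto\sqrt{x^{\mu_\nu}}\,c_\nu r_\nu^2$$
defines a $B$-equivariant homomorphism $\C[[t_1,\dots,t_N]]\to E'$, and hence a $\theta$-point $\xi$ of $\widetilde X$. A non-zero convergent power series does not vanish on a non-empty open subset of $E^N$. So we may choose the $r_\nu$ in such a way that $\xi$ lies in any prescribed non-empty Zariski open subset. Then the classes of the $f_l(\xi)$ are independent. The values $e_l(\xi)$ are squares in $E$ by Hensel's lemma. Thus
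$$f_l(\xi)\in g_l\prod_\nu c_\nu^{m_{l\nu}}\cdot E^{\times2},$$
where $g_l\in E^\times$ does not depend on the $c_\nu$ and $r_\nu$.

If some $m_{l\nu}$ were odd, we could choose the $c_\nu$ so that $f_l(\xi)$ is a square. This is impossible. Hence all $m_{l\nu}$ are even, that is, the divisors $D_l'$ do not pass through $\tilde z$. The monomial $\prod_\nu t_\nu^{m_{l\nu}/2}$ is then a local equation of $D_l$. Its weight $\lambda_l$ is the character by which $B$ acts on the fiber of $L_l$ at $\tilde z$. By (\ref{weight}) we have $f_l(\xi)\in x^{\lambda_l}E^{\times2}$. Therefore $\lambda_1,\lambda_2,\lambda_3$ form a basis of the character group of $B$.

Now let $Y$ be a connected component of $\widetilde X^B$. Since $D_l'$ does not meet $Y$, the line bundle $L_l^{\otimes2}$ is trivial on $Y$. Thus
$$c_1(L_l)|_Y\equiv\lambda_l\pmod{\mathcal T(Y)\otimes S(B)}.$$
It follows that the restriction of $\delta=\widetilde w-d_B\in\Ch_B(\widetilde X)$ to $Y$ lies in $\mathcal T(Y)\otimes S(B)$. As $p$ is birational, $p_*\delta=w-d_B$. The proposition now follows from Lemma \ref{localization}.
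\end{proof}

Next we realize $M$ as a field of invariants. Let
$$\Pi=\{\pm1\}^I\times\prod_{j\in J}B_j,\qquad B_j=B,$$
and let $\chi_i$, $i\in I$, be the coordinate characters of the first factor. Let $V$ be the sum of all coordinate characters of $\Pi$. We denote the coordinates on $V$ by $s_i$ and $\beta_{jl}$.

Let $R_j$ be the sum of the seven non-trivial characters of $B_j$, with coordinates $v_\psi$. On $R_j\oplus\chi_i$, with last coordinate $v_0$, we have the $\Pi$-invariant quadratic form $\sum_{\psi\in\Psi}v_\psi^2-v_0^2$. Let $Q_{ij}\subset\mathbb P(R_j\oplus\chi_i)$ be its quadric, and put
\begin{equation}
\label{X}
X=V\times\prod_{i\in I,\ j\in J}Q_{ij}.
\end{equation}
The formulas
$$a_i=s_i^2,\qquad b_{jl}=\beta_{jl}^2,\qquad u_{ij\psi}=\frac{s_i\,v_\psi}{\beta_j^\psi\,v_0},$$
where $v_\psi$ and $v_0$ are the coordinates on $Q_{ij}$, define a $\Pi$-invariant rational map $X\dashrightarrow Z$. It identifies $Z$ with the quotient by $\Pi$ of the open subset on which all $s_i$, $\beta_{jl}$ and $v_0$ are non-zero. Hence $M=\C(X)^\Pi$.

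\begin{lemma}
\label{points}
There exist an embedding $\iota\colon A\to\Pi$ and a point $o\in X^{\iota(A)}$ with the following property. For every $j\in J$ there are an embedding $\theta_j\colon B\to\Pi$ and a point $z_j\in X^{\theta_j(B)}$ such that
\begin{enumerate}
\item every $\theta_j$-point of $X$ lying over $Z$ is mapped to a special point,
\item $\iota(j)\in\theta_j(B)$,
\item $o$ and $z_j$ lie in the same connected component of $X^{\iota(j)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $j=(j_1,j_2)\in J$ choose $\kappa(j)\in\{1,2\}$ such that $\bar\jmath=j_{\kappa(j)}\in B$ is non-trivial. Let $C_j\subset B_j$ be the subgroup of order $2$ generated by $\bar\jmath$. Choose also a homomorphism $\ell_j\colon A\to C_j$ with $\ell_j(j)=\bar\jmath$. We define $\iota$ by
$$\chi_{(\kappa,\psi)}(\iota(g))=\psi(g_\kappa),\qquad \iota(g)_j=\ell_j(g)\qquad\text{for }g=(g_1,g_2)\in A.$$
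The first formula shows that $\iota$ is injective.

The eigenspaces of $\bar\jmath$ on $R_j$ are non-degenerate, of dimensions $3$ and $4$. Let $o_{ij}\in Q_{ij}$ be an isotropic line in the eigenspace with eigenvalue $\chi_i(\iota(j))$. This point is fixed by every element of $\Pi$ whose $j$-th component lies in $C_j$. Hence $o=(0,(o_{ij}))$ is fixed by $\iota(A)$.

Now fix $j\in J$. We define the components of $\theta=\theta_j$ as follows.
\begin{itemize}
\item The component $B\to B_j$ is the identity.
\item For $h\neq j$ the component $B\to B_h$ is any homomorphism with values in $C_h$ which takes $\bar\jmath$ to $\ell_h(j)$.
\item For $i=(\kappa(j),\psi)$ we set $\chi_i\circ\theta=\psi$.
\item For the other $i\in I$ we let $\chi_i\circ\theta$ be any non-trivial character of $B$ which takes the value $\chi_i(\iota(j))$ at $\bar\jmath$.
\end{itemize}
Then $\theta$ is injective and $\theta(\bar\jmath)=\iota(j)$, which proves (2).

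Let $\zeta\in Z(E)$ be the image of a $\theta$-point. By (\ref{weight}), applied to the functions $\beta_{jl}$ and $s_i$, it satisfies the first two conditions of Definition \ref{special} for the type $(j,\kappa(j))$. For $h\neq j$ the square classes of $b_{h1}(\zeta),b_{h2}(\zeta),b_{h3}(\zeta)$ generate a group of order at most $2$. So $\pi'_h(\zeta)$ has two entries in the same square class, and it is isotropic. This proves (1).

For every $i\in I$ the character $\chi_i\circ\theta$ is non-trivial. Its eigenspace in $R_j\oplus\chi_i$ is therefore a non-degenerate plane. Let $z_{ij}\in Q_{ij}$ be an isotropic line in this plane. We define $z_j$ as the point obtained from $o$ by replacing $o_{ij}$ with $z_{ij}$ for all $i\in I$. It is fixed by $\theta(B)$.

Both lines $o_{ij}$ and $z_{ij}$ lie in the eigenspace of $\iota(j)$ on $R_j\oplus\chi_i$ with eigenvalue $\chi_i(\iota(j))$. This eigenspace is non-degenerate of dimension $4$ or $5$. Its quadric is connected and is fixed pointwise by $\iota(j)$. This proves (3).
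\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the theorem is false. Let $f_1,f_2,f_3\in k\subset\C(X)^\Pi$ be the functions given by Corollary \ref{onerho}, where $X$ is the variety (\ref{X}). Let $w\in\Ch^4_\Pi(X)$ be the class attached to them by Proposition \ref{cycle}. By Lemma \ref{points}(1) all embeddings $\theta_j$ are good. Hence $w(z_j)=d_B$ for every $j\in J$.

Consider $w(o)\in S(A)$. It is a homogeneous polynomial of degree $4$ on the $\F_2$-vector space $A$ of dimension $6$. By Chevalley's theorem, a form over a finite field whose degree is less than the number of variables has a non-trivial zero. So $w(o)$ vanishes at some $j\in J$. In other words, its restriction to the subgroup $C$ generated by $\iota(j)$ is zero.

By Lemma \ref{points}(2) and (3) the elements $w(o)$ and $w(z_j)$ have the same restriction to $C$. Thus $d_B$ restricts to zero on a subgroup of order $2$ of $B$. This contradicts (\ref{dickson}).
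\end{proof}

\begin{rem}
The construction does not work with $2$-fold Pfister forms. In that case one eigenspace of $\bar\jmath$ on $R_j$ is a line, and the points $o_{ij}$ need not exist. This agrees with the fact that a Brauer class split by a quadratic extension is the class of a single quaternion algebra.
\end{rem}

\section{Witt kernels of quadrics}

We now number the elements $a_i\in k^\times$ by $i=1,\dots,14$. Let $n\geq28$ and $m=n-14$. Put $t_1=1$, and let $F=k(t_2,\dots,t_m)$ be a rational function field. We consider the forms
$$q=\bigl(\perp_{i=1}^{14}t_i\qf{1,a_i}\bigr)\perp\qf{t_{15},\dots,t_m},\qquad \tau=\pf{t_2,\dots,t_m}$$
over $F$. Note that $\dim q=n$ and that $q$ represents $1$. Let $\mathcal P(q)\subset W(F(q)/F)$ be the ideal generated by the Pfister forms which become hyperbolic over $F(q)$.

Let $\widehat F=k((t_2))\dots((t_m))$, so that $W(\widehat F)=W(k)[\Lambda]$ by (\ref{springer}). We denote by $\partial\colon W(\widehat F)\to W(k)$ the additive map which takes the coefficient of $1\in\Lambda$.

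\begin{lemma}
\label{residue}
For every $\eta\in\mathcal P(q)$ the class $\partial(\eta_{\widehat F})$ lies in the ideal generated by the Pfister forms contained in $\mathcal J$.
\end{lemma}
\begin{proof}
We may assume that $\eta$ is a multiple of a Pfister form $\rho\in W(F(q)/F)$, and that $\rho_{\widehat F}$ is anisotropic. Every square class of $\widehat F$ is represented by an element of $k^\times$ times a monomial. Using the relation $\pf{c,c'}\simeq\pf{c,cc'}$, we can therefore write
$$\rho_{\widehat F}\simeq\rho_0\otimes\pf{c_1e_1,\dots,c_re_r},$$
where $\rho_0$ is a Pfister form over $k$, the $c_\nu$ lie in $k^\times$, and the monomials $e_\nu$ are independent in $\Lambda$. Every residue form of $\rho_{\widehat F}$ is thus either zero or similar to $\rho_0$. Hence $\partial(\eta_{\widehat F})\in\rho_0W(k)$.

By the subform theorem, $q_{\widehat F}$ is a subform of $\rho_{\widehat F}$. Comparing the residue forms at $t_i$, we see that $\qf{1,a_i}$ is similar to a subform of $\rho_0$ for $i=1,\dots,14$. So $\rho_0$ is isotropic, and hence hyperbolic, over each $k(\sqrt{a_i})$. Therefore $\rho_0\in\mathcal J$.
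\end{proof}

\begin{thm}
\label{quadric}
The form $\tau\otimes\varphi$ lies in $W(F(q)/F)$ but not in $\mathcal P(q)$. Hence for every $n\geq28$ there is a quadratic form of dimension $n$, over a finitely generated extension of $\C$, whose Witt kernel is not a Pfister ideal.
\end{thm}
\begin{proof}
Let $L=M(t_2,\dots,t_m)$. It is a cyclic extension of $F$ of degree $63$. By (\ref{sum}) we have
\begin{equation}
\label{overL}
(\tau\otimes\varphi)_L\simeq\ \perp_{j\in J}\tau\otimes\pi_j .
\end{equation}
The Pfister form $\tau\otimes\pi_j$ contains $t_1\pi_j\perp\dots\perp t_m\pi_j$, and by (\ref{subform}) it contains $q_L$. So $\tau\otimes\varphi$ is hyperbolic over $L(q)$. Since $[L(q):F(q)]$ is odd, it is hyperbolic over $F(q)$.

On the other hand, $\partial\bigl((\tau\otimes\varphi)_{\widehat F}\bigr)=\varphi$. By Lemma \ref{residue} and Theorem \ref{main} the form $\tau\otimes\varphi$ does not lie in $\mathcal P(q)$.
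\end{proof}

\begin{cor}
\label{descent}
For the cyclic extension $L/F$ of degree $63$ the following holds.
\begin{enumerate}
\item There is a form over $F$ which does not lie in $\mathcal P(q)$, but whose extension to $L$ lies in $\mathcal P(q_L)$.
\item The Scharlau transfer $\Tr_{L/F}$ does not map $\mathcal P(q_L)$ into $\mathcal P(q)$.
\end{enumerate}
\end{cor}
\begin{proof}
The first statement follows from (\ref{overL}) and Theorem \ref{quadric}. For the second one, note that $\tau\otimes\varphi=\Tr_{L/F}(\tau\otimes\pi_{j_0})$.
\end{proof}

\begin{rem}
We make no claim that $28$ is the smallest possible dimension. We also do not know whether $W(F(q)/F)$ is always generated by the transfers of the ideals $\mathcal P(q_L)$, where $L$ runs over all finite extensions of $F$.
\end{rem}

\end{document}
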